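# Minimal dynamics of C\*-algebras and gauge groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** To a unital separable C\*-algebra $A$ we attach the connected Polish group $G_A\le\mathrm{Aut}(A)$ of automorphisms that are approximately implemented by unitaries homotopic to $1$. We compute the universal minimal flow of $G_A$ for every classifiable $A$: it is a singleton if $A$ has a trace, and the state space of $A$ otherwise. The traceless case rests on an extension of a theorem of Gromov and Milman, namely that $A$ is nuclear iff the identity component of its stable unitary group is extremely amenable in norm. The same tools produce a connected Polish group with the generic point property and non-metrizable universal minimal flow, answering a question of Basso and Zucker.

The tracial case rests on a Lipschitz procedure for filling spheres by discs. With it we prove that the group of continuous gauge transformations of any principal bundle with compact base and compact Lie structure group is amenable. This solves the continuous case of a problem of Carey and Grundling.

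## 1. Introduction

This paper concerns the minimal dynamics of two classical families of infinite-dimensional groups: groups of unitaries and automorphisms of C\*-algebras, and gauge groups. Conventions, and the results that we quote, are collected in Section 2.

A *flow* of a topological group $G$ is a compact space on which $G$ acts continuously. Among the minimal flows there is a largest one, the *universal minimal flow* $\mathrm M(G)$. The group is *amenable* if each of its flows carries an invariant probability measure, and *extremely amenable* if $\mathrm M(G)$ is a singleton. For automorphism groups of countable structures, Kechris, Pestov and Todorčević [KPT] turned the computation of $\mathrm M(G)$ into a problem of Ramsey theory.

Following Basso and Zucker [BZ], write $\mathsf{PCMD}$ for the class of Polish groups with $\mathrm M(G)$ metrizable. Write $\mathsf{GPP}$ for the class of those where $\mathrm M(G)$ has a comeager orbit; these are the Polish groups with *tractable minimal dynamics*. We have $\mathsf{PCMD}\subseteq\mathsf{GPP}$ [BMT], and membership in either class is certified by a large extremely amenable subgroup [MNT, Zu]. Groups acting on dendrites show that the inclusion is strict [Kw, BT], but none of the examples in [Kw, BT, BZ] is connected. For connected groups, certificates are hard to find. They are known for the circle [Pe1] and for the Poulsen simplex and its noncommutative version [BLLM], while homeomorphism groups of manifolds of dimension at least two lie outside $\mathsf{PCMD}$ [GTZ, BCV].

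Operator algebras have supplied examples from the start. Gromov and Milman [GM] proved that $\mathrm U(\infty)=\bigcup_n\mathrm U(n)$ is extremely amenable in the operator norm. In the *weak* topology, amenability of the unitary group characterizes nuclearity [dH, Pa], and extreme amenability is well understood [GP]. Less is known for topologies coming from the norm. Automorphism groups of UHF algebras are treated in [E+]. Alekseev, Schmidt and Thom [AST] conjectured a characterization of norm amenability of $\mathrm U(A)$ and verified it for finite classifiable algebras with torsion-free $K_0$; see also [Oz].

Underlying that conjecture is an older problem. Carey and Grundling [CG] asked whether gauge groups such as $\mathrm C(X,\mathrm{SU}(n))$ are amenable. Malliavin and Malliavin [MM] had shown this when $X$ is an interval or a circle. To our knowledge, the problem has remained open in every higher dimension.

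We consider the following questions.

- What is $\mathrm M(G_A)$ when $A$ is a classifiable C\*-algebra?
- Does the theorem of Gromov and Milman survive when $\mathbb C$ is replaced by a C\*-algebra?
- Does $\mathsf{GPP}\setminus\mathsf{PCMD}$ contain a connected group [BZ, Question 6.6]?
- Are gauge groups amenable?

Theorem 7.2 answers the first: **$\mathrm M(G_A)$ is a singleton if $A$ has a tracial state, and is the state space of $A$ otherwise.** For instance, the automorphism group of the Jiang–Su algebra is extremely amenable, and the universal minimal flow of $\mathrm{Aut}(\mathcal O_n)$ is the state space of $\mathcal O_n$. Theorem 3.3 shows that **the theorem of Gromov and Milman holds over $A$ exactly when $A$ is nuclear.** Theorem 4.5 constructs a connected group in $\mathsf{GPP}\setminus\mathsf{PCMD}$. Theorem 6.2 shows that **continuous gauge groups are amenable, over any compact base and for any compact Lie structure group.** As a consequence, the torsion hypothesis can be removed from the theorem of [AST]. We do not treat smooth gauge groups.

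Two techniques carry the paper.

**Stable uniqueness as a Ramsey theorem:** Over a nuclear algebra, finitely many null-homotopic unitaries can be conjugated approximately to the identity after scalar matrices are added to both sides. Statements of this kind, and the device of shifting blocks along a homotopy, come from the classification program [Li, DE]. We observe that the added scalars can be absorbed by the theorem of Gromov and Milman. Together with an argument of Kishimoto, Ozawa and Sakai [KOS], this yields certificates for purely infinite algebras.

**Uniform fillings:** In a compact Lie group one cannot in general choose a path between two points continuously in the endpoints. We show that one can choose a *mean* on such paths in a Lipschitz and equivariant way, by attaching a minimal idempotent ultrafilter of loops at both ends. Applied to groups of maps on spheres, this lets us remove the cells of a complex one dimension at a time, until only a compact group is left.

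## 2. Background

### 2.1. Means and fixed points

Products carry the maximum metric, and function spaces carry the supremum metric. For a metric space $Y$, let $\mathrm{Lip}(Y)$ be the set of $1$-Lipschitz functions $Y\to[0,1]$. It is compact under pointwise convergence, and its members extend to any metric space containing $Y$. A *mean* on $Y$ is a positive unital linear functional on the bounded Lipschitz functions. The multiplicative means form the Samuel compactification $\mathrm{Sa}(Y)$, and each is a pointwise limit of evaluations. For a function $c$ on a group, put $c_u(g)=c(ug)$.

The next two facts can be found in [Pe2, GH].

**Fact 2.1.** Let $G$ have a bi-invariant metric, and let $D\subseteq G$ generate a dense subgroup. Then $G$ is amenable iff for all finite $F\subseteq D$, finite $\mathcal C\subseteq\mathrm{Lip}(G)$ and $\varepsilon>0$, there is a mean $m$ on $G$ with
$$|m(c_u)-m(c)|<\varepsilon\qquad(c\in\mathcal C,\ u\in F).$$
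It is extremely amenable iff $m$ can always be taken multiplicative.

In particular, such a $G$ is amenable if each of its finite subsets can be approximated in a continuous homomorphic image of an amenable group. Amenability passes to open subgroups and to products with compact groups.

**Fact 2.2.**

1. $\mathrm U(\infty)$ is extremely amenable in the operator norm [GM].
2. $\mathrm{Homeo}_+[0,1]$ is extremely amenable [Pe1].
3. Let $C$ be a finite product of groups $\mathrm{SU}(n)$ with $n\ge N$, given the Riemannian product of the Hilbert–Schmidt metrics. Every $1$-Lipschitz function on $C$ has Haar variance at most $2/N$. (The Ricci curvature is at least $N/2$, and Lichnerowicz's bound applies.)

A closed subgroup $H\le G$ is *presyndetic* if for each identity neighborhood $V$ there is a finite $F$ with $G=FVH$.

**Fact 2.3** ([Zu]; [BZ, Section 7]). If $G$ is Polish and $H\le G$ is closed, presyndetic and extremely amenable, then $G\in\mathsf{GPP}$ and $\mathrm M(G)\cong\mathrm{Sa}(G/H)$.

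Here the continuous functions on $\mathrm{Sa}(G/H)$ are the bounded right uniformly continuous functions on $G$ that are constant on the cosets $gH$.

### 2.2. C\*-algebras

Throughout, $A$ is a unital C\*-algebra. Its unitary group $\mathrm U(A)$ has the norm topology, with identity component $\mathrm U^0(A)$. Put $\mathrm U^0_\infty(A)=\bigcup_n\mathrm U^0(M_n(A))$, with the inclusions $u\mapsto u\oplus1$. This is dense in the identity component of the group of unitaries in $1+A\otimes\mathcal K$.

For separable $A$, let $G_A$ be the closure of $\{\mathrm{Ad}\,u:u\in\mathrm U^0(A)\}$ in $\mathrm{Aut}(A)$, with the topology of pointwise norm convergence. The state space $\mathrm S(A)$ is a $G_A$-flow under $g\cdot\varphi=\varphi\circ g^{-1}$. When $A$ is the Jiang–Su algebra $\mathcal Z$ or a Cuntz algebra $\mathcal O_n$ with $2\le n\le\infty$, the group $\mathrm U(A)$ is connected and $G_A=\mathrm{Aut}(A)$ [JS, Ro].

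A *Kirchberg algebra* is a separable, simple, nuclear, purely infinite C\*-algebra. We use the following standard results [BO, Ro]. We write $\omega_\eta$ for the state given by a unit vector $\eta$.

**Fact 2.4.** Let $A$ be a Kirchberg algebra acting irreducibly on a Hilbert space $\mathcal H$.

1. (Kadison) $\mathrm U^0(A)$ acts transitively on the unit sphere of $\mathcal H$. If $\|\eta-\zeta\|\to0$, then the unitary carrying $\eta$ to $\zeta$ can be taken to tend to $1$ in norm.
2. (Glimm) For any finite-dimensional $\mathcal L\subseteq\mathcal H$, the states $\omega_\chi$ with $\chi\perp\mathcal L$ are dense in $\mathrm S(A)$.
3. (Excision) Given a pure state $\omega$, a finite $E\subseteq A$ and $\varepsilon>0$, some projection $p\neq0$ has $\|pap-\omega(a)p\|<\varepsilon$ for $a\in E$.
4. (Cuntz) If $p\ne0$ and $q\ne1$ are projections, then $uqu^*\le p$ for some $u\in\mathrm U^0(A)$.
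5. (Zhang, Brown) Every non-zero, non-unital hereditary subalgebra of $A$ is isomorphic to $A\otimes\mathcal K$, and its inclusion into $A$ is an isomorphism on $K_1$.

A *cell complex* is a C\*-algebra obtained from $0$ by finitely many steps of the following two kinds. We may replace $B$ by $B\oplus M_n$, adding a cell of dimension $0$. Or we may replace $B$ by
$$\{(b,f):f\in\mathrm C(\mathbb D^d,M_n),\ f|_{S^{d-1}}=\alpha(b)\},$$
where $\alpha\colon B\to\mathrm C(S^{d-1},M_n)$ is a unital $*$-homomorphism, adding a cell of dimension $d$. Every irreducible representation of a cell complex is equivalent to evaluation at a point of a cell.

Call $A$ *approximately cellular* (*of dimension at most $d$*) if each finite subset of $A$ can be approximated arbitrarily well in the image of a unital $*$-homomorphism from a cell complex (with cells of dimension at most $d$). Call $A$ *classifiable* if it is separable, simple, nuclear and $\mathcal Z$-stable, and satisfies the UCT.

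**Fact 2.5.** Every unital inductive limit of subhomogeneous algebras is approximately cellular [ENST]. A classifiable algebra with no tracial state is a Kirchberg algebra. A classifiable algebra with a tracial state is approximately cellular of dimension at most $2$.

The last assertion combines the classification theorem with Elliott's models; see [El, TWW, CETWW, ENST]. For $\mathcal Z$ it holds by construction.

## 3. Stable unitary groups

This section extends the theorem of Gromov and Milman to nuclear algebras. We begin with a familiar form of nuclearity; compare [Oz].

**Lemma 3.1.** *Let $A$ be nuclear, $E\subseteq\mathrm U(A)$ finite and $\delta>0$. There are a column $V\in M_{n,1}(A)$ with $V^*V=1$ and scalar matrices $\sigma_u\in\mathrm U(n)$ such that $\|\sigma_uV-Vu\|<\delta$ for $u\in E$.*

*Proof.* Choose unital completely positive maps $\varphi\colon A\to M_m$ and $\psi\colon M_m\to A$ with $\|\psi\varphi(u)-u\|<\delta^2/2$ on $E$. The matrix $(\psi(e_{ij}))$ is positive, so we can write $\psi(e_{ij})=\sum_kb_{ki}^*b_{kj}$. The column $V_0=(b_{kj})_{j,k}$ then satisfies $\psi(x)=V_0^*(x\otimes1_m)V_0$.

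The scalar contraction $\varphi(u)\otimes1_m$ is the upper left corner of a unitary $\sigma_u$ of twice the size. Pad $V_0$ with zeros to obtain $V$. Writing $T=V^*\sigma_uV=\psi\varphi(u)$, we have
$$(\sigma_uV-Vu)^*(\sigma_uV-Vu)=(u-T)^*u+u^*(u-T),$$
which has norm less than $\delta^2$. ∎

**Lemma 3.2.** *Let $A$ be nuclear, $F\subseteq\mathrm U^0(A)$ finite and $\varepsilon>0$. There are scalar matrices $\tau_u\in\mathrm U(N)$ and a single $w\in\mathrm U^0(M_{N+1}(A))$ such that*
$$\|(u\oplus\tau_u)w-w(1\oplus\tau_u)\|<\varepsilon\qquad(u\in F).$$

*Proof.* Fix a small $\delta>0$. For each $u\in F$ choose unitaries $1=u_0,u_1,\dots,u_m=u$ with $\|u_{j+1}-u_j\|<\delta$, using the same $m$ for every $u$. Apply Lemma 3.1 to the set $E$ of all the $u_j$, and form the self-adjoint unitary
$$W=\begin{pmatrix}0&V^*\\V&1-VV^*\end{pmatrix}\in M_{n+1}(A).$$

Let $v\in E$. The first column of the unitary $W(1\oplus\sigma_v)W$ is within $\delta$ of $(v,0,\dots,0)^{\mathsf T}$. Taking adjoints, its first row is within $\delta$ of $(v,0,\dots,0)$. Hence the lower right corner is within $\delta^2$ of a unitary $v'$, and
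$$\|W(1\oplus\sigma_v)W-v\oplus v'\|\le3\delta.$$

Put $\tau_u=\bigoplus_{j<m}(1\oplus\sigma_{u_j})$ and $W'=1\oplus W\oplus\dots\oplus W$. Up to $3\delta$, conjugation by $W'$ carries $u\oplus\tau_u$ and $1\oplus\tau_u$ to
$$u_m\oplus\bigoplus_{j<m}(u_j\oplus u_j')\qquad\text{and}\qquad u_0\oplus\bigoplus_{j<m}(u_j\oplus u_j')$$
respectively. There is a permutation matrix $\Pi$, independent of $u$, such that conjugation by $\Pi^*$ carries the first of these to $u_0\oplus\bigoplus_{j<m}(u_{j+1}\oplus u_j')$. This is within $\delta$ of the second.

So $w=W'\Pi W'$ works with error $7\delta$. It is conjugate to a scalar unitary, and therefore lies in the identity component. ∎

**Theorem 3.3.** *The following are equivalent.*

1. *$A$ is nuclear.*
2. *$\mathrm U^0_\infty(A)$ is extremely amenable in the norm topology.*
3. *$\mathrm U^0_\infty(A)$ is amenable in the norm topology.*

*Proof.* (1)⇒(2): Write $G=\mathrm U^0_\infty(A)$. Fix finite sets $F\subseteq\mathrm U^0(M_k(A))$ and $\mathcal C\subseteq\mathrm{Lip}(G)$, and fix $\varepsilon>0$. Let $T\le G$ consist of the scalar unitaries that fix the first $k$ coordinates. Then $T\cong\mathrm U(\infty)$, and $T$ commutes with $F$.

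The group $T$ acts continuously by conjugation on the compact space $\mathrm{Lip}(G)^{\mathcal C}$. By Fact 2.2(1), the orbit closure of $(c)_{c\in\mathcal C}$ contains a fixed point $(c')_{c\in\mathcal C}$.

Lemma 3.2, applied to $M_k(A)$, gives $w\in G$ and $t_u\in T$ with $\|uw-t_u^{-1}wt_u\|<\varepsilon$ for $u\in F$. Since each $c'$ is invariant under conjugation by $T$, we get $|c'(uw)-c'(w)|<\varepsilon$.

Now choose $t\in T$ such that $|c(t^{-1}gt)-c'(g)|<\varepsilon$ for all $c\in\mathcal C$ and $g\in\{w\}\cup Fw$, and put $w_1=t^{-1}wt$. As $uw_1=t^{-1}uwt$, we have $|c(uw_1)-c(w_1)|<3\varepsilon$. Apply Fact 2.1.

(2)⇒(3): Clear.

(3)⇒(1): This is the argument of [dH, Pa]. Let $\pi$ be a non-degenerate representation of $A\otimes\mathcal K$, generating a von Neumann algebra $M$. For each bounded operator $x$, the map $u\mapsto\pi(u)x\pi(u)^*$ is Lipschitz on $\mathrm U^0_\infty(A)$. Averaging it against an invariant mean gives a conditional expectation onto $M'$. So $M$ is injective for every $\pi$, and $A$ is nuclear by the theorems of Connes and Choi–Effros [BO]. ∎

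## 4. Purely infinite algebras

In this section, **$A$ is a Kirchberg algebra acting irreducibly on $\mathcal H$**. We show that the stabilizer of a unit vector is a certificate for $G_A$. We then refine the topology of $G_A$ to obtain our connected example.

### 4.1. Stabilizers and almost central unitaries

**Lemma 4.1.** *For a unit vector $\Omega$, the group $H_\Omega=\{u\in\mathrm U^0(A):u\Omega=\Omega\}$ is extremely amenable in the norm topology.*

*Proof.* Consider the hereditary subalgebra $B=\{a:a\Omega=a^*\Omega=0\}$. By Kadison transitivity it is non-zero, and a unit of $B$ would be the projection onto $\Omega^\perp$. As $A$ contains no rank-one operator, $B$ is non-unital. So $B\cong A\otimes\mathcal K$ by Fact 2.4(5).

If $u\in H_\Omega$, then $u\in1+B$, and the class of $u$ vanishes in $K_1(A)$, hence in $K_1(B)$. Since $B$ is stable, $H_\Omega$ is exactly the identity component of the group of unitaries in $1+B$. Apply Theorem 3.3. ∎

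The next lemma is a uniform version of a result of [KOS], with an added cutoff $g$. The proof follows their method.

**Lemma 4.2.** *Given a finite $E\subseteq A$ and $\varepsilon>0$, there are a finite $E'\subseteq A$ and $\delta>0$ with the following property. Suppose that*

- *$g\in A$ is a positive contraction with $\|[g,a]\|<\delta$ for $a\in E$;*
- *$\eta,\zeta$ are unit vectors with $\|g\eta-\eta\|<\delta$ and $\|g\zeta-\zeta\|<\delta$;*
- *$|\omega_\eta(a)-\omega_\zeta(a)|<\delta$ for $a\in E'$.*

*Then some $z\in\mathrm U^0(A)$ has $z\eta=\zeta$ and satisfies $\|[z,a]\|<\varepsilon$, both for all $a\in E$ and for all contractions $a\in A$ with $ga=ag=0$.*

*Proof.* Let $V=(b_1,\dots,b_n)^{\mathsf T}$ be a column as in Lemma 3.1, and put $\theta(x)=\sum_ib_i^*xb_i$. Scalar matrices commute with $1_n\otimes x$, so
$$\|u^*\theta(x)u-\theta(x)\|\le2\|\sigma_uV-Vu\|\,\|x\|.$$
As $E$ lies in the span of finitely many unitaries, we can choose $V$ so that $\|[\theta(x),a]\|\le\varepsilon/10$ for all $a\in E$ and all contractions $x$. Let $E'=\{b_i^*b_j:i,j\le n\}$. Below, $o(1)$ denotes a quantity tending to $0$ with $\delta$, uniformly in $g,\eta,\zeta$.

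Define $S_\eta\colon\mathbb C^n\to\mathcal H$ by $S_\eta e_i=b_i\eta$, and define $S_\zeta$ likewise. The hypothesis on $E'$ gives $\||S_\eta|-|S_\zeta|\|=o(1)$.

Suppose first that $S_\eta$ and $S_\zeta$ have orthogonal ranges. Write $S_\eta=J_\eta|S_\eta|$ and $S_\zeta=J_\zeta|S_\zeta|$, where $J_\eta,J_\zeta$ are isometries with orthogonal ranges. If $P$ projects onto the range of $J_\eta-J_\zeta$, then
$$P(S_\eta+S_\zeta)=\tfrac12(J_\eta-J_\zeta)(|S_\eta|-|S_\zeta|),$$
$$(1-P)(S_\eta-S_\zeta)=\tfrac12(J_\eta+J_\zeta)(|S_\eta|-|S_\zeta|).$$
By Kaplansky density, some positive contraction $x\in A$ therefore has $\|xb_i(\eta+\zeta)\|=o(1)$ and $\|(1-x)b_i(\eta-\zeta)\|=o(1)$ for every $i$.

Put $h=g\theta(x)g$. Since $\sum b_i^*b_i=1$, we get $\|h(\eta+\zeta)\|=o(1)$ and $\|(1-h)(\eta-\zeta)\|=o(1)$. Thus $e^{i\pi h}$ almost fixes $\eta+\zeta$ and almost negates $\eta-\zeta$, so $\|e^{i\pi h}\eta-\zeta\|=o(1)$. Moreover, $\|[e^{i\pi h},a]\|\le\pi\varepsilon/10+o(1)$ for $a\in E$, and $e^{i\pi h}$ commutes with $a$ whenever $ga=ag=0$.

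In general, Fact 2.4(2) gives a unit vector $\chi$ orthogonal to all $b_i^*b_j\eta$ and $b_i^*b_j\zeta$, with $\|g\chi-\chi\|<\delta$ and with $\omega_\chi$ within $\delta$ of $\omega_\eta$ on $E'$. Apply the first case to $(\eta,\chi)$ and to $(\chi,\zeta)$, and multiply the two unitaries. By Fact 2.4(1), a further unitary within $o(1)$ of $1$ makes $z\eta=\zeta$ exact. ∎

### 4.2. The state space

**Lemma 4.3.** *Every $\mathrm U^0(A)$-orbit in $\mathrm S(A)$ is dense.*

*Proof.* Let $\varphi$ be a state and $\omega$ a pure state. Given $E$ and $\varepsilon$, take $p$ as in Fact 2.4(3). The algebra $A$ has arbitrarily many non-zero orthogonal projections, so some projection $q\ne1$ has $\varphi(q)>1-\varepsilon$. Choose $u\in\mathrm U^0(A)$ with $uqu^*\le p$.

The state $\psi=\varphi\circ\mathrm{Ad}\,u^*$ has $\psi(p)>1-\varepsilon$. So for $a\in E$, the number $\psi(a)$ is close to $\psi(pap)$, and hence to $\omega(a)$. The orbit closure of $\varphi$ thus contains all pure states, which are dense by Fact 2.4(2). ∎

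**Theorem 4.4.** *If $A$ is a unital Kirchberg algebra, then $\mathrm M(G_A)\cong\mathrm S(A)$.*

*Proof.* By Lemma 4.3, it is enough to find a $G_A$-map from $\mathrm S(A)$ to an arbitrary $G_A$-flow $X$. Let $\mathrm U^0(A)$ act on $X$ through $\mathrm{Ad}$, and fix a unit vector $\Omega$. By Lemma 4.1, some $\xi\in X$ is fixed by $H_\Omega$. We claim that
$$\omega_{u\Omega}\longmapsto u\xi\qquad(u\in\mathrm U^0(A))$$
is well defined and uniformly continuous.

Fix an entourage of $X$. There are $E$ and $\varepsilon$ such that any $z$ with $\|[z,a]\|<\varepsilon$ on $E$ moves every point of $X$ within this entourage. Take $E'$ and $\delta$ from Lemma 4.2, and let $g=1$. If $\omega_{u\Omega}$ and $\omega_{v\Omega}$ are $\delta$-close on $E'$, there is such a $z$ with $zu\Omega=v\Omega$. Then $v^*zu\in H_\Omega$, so $v\xi=zu\xi$. This proves the claim.

The map is $\mathrm U^0(A)$-equivariant, and its domain is dense. Its continuous extension to $\mathrm S(A)$ is a $G_A$-map. ∎

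### 4.3. A connected group in $\mathsf{GPP}\setminus\mathsf{PCMD}$

Let $A=\mathcal O_\infty$, generated by isometries $s_1,s_2,\dots$ with orthogonal range projections $q_n=s_ns_n^*$. Let $\mathcal D\subseteq\ell^\infty(\mathbb N,A)$ be the separable C\*-algebra generated by the constant sequences and the single sequence $(q_n)_n$. The group $\mathrm U(A)$ acts on $\mathcal D$ by conjugation. Let $G$ be the closure of its image in $\mathrm{Aut}(\mathcal D)$.

**Theorem 4.5.** *The Polish group $G$ is connected, and $G\in\mathsf{GPP}\setminus\mathsf{PCMD}$.*

*Proof.* As $\mathrm U(A)$ is connected, so is $G$. The identity neighborhoods of $G$ pull back to the filter on $\mathrm U(A)$ generated by the sets
$$V_{N,\varepsilon}=\Big\{z:\ \max_{j\le N}\|[z,s_j]\|\le\varepsilon,\ \ \sup_n\|[z,q_n]\|\le\varepsilon\Big\}.$$

The states taking the value $1$ on every $s_1^\ell s_1^{*\ell}$ form a non-empty closed face of $\mathrm S(A)$. Let $\omega$ be an extreme point of this face, with GNS vector $\Omega\in\mathcal H$. Let $H\le G$ be the closure of the image of $H_\Omega$. It is extremely amenable by Lemma 4.1.

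We show that $H$ is presyndetic. Fix $N$ and $\varepsilon$, and take $E'$ and $\delta$ from Lemma 4.2 for $E=\{s_j,q_j:j\le N\}$. Put
$$g_\ell=\sum_{\mu\in\{1,\dots,N\}^\ell}s_\mu s_\mu^*,\qquad g=\frac1L\sum_{\ell=1}^Lg_\ell,$$
where $s_\mu=s_{\mu_1}\cdots s_{\mu_\ell}$ and $L>1/\delta$.

For $j\le N$ we have $g_\ell s_j=s_jg_{\ell-1}$, with $g_0=1$, so $\|[g,s_j]\|\le1/L$. The element $g$ commutes with every $q_n$, and $gq_n=0$ for $n>N$. Also $g\Omega=\Omega$, since $g_\ell\ge s_1^\ell s_1^{*\ell}$.

Let $O\subseteq\mathrm S(A)$ be the open neighborhood of $\omega$ consisting of the states $\varphi$ that are $\delta$-close to $\omega$ on $E'$ and have $\varphi((1-g)^2)<\delta^2$. By Lemma 4.2, every unit vector $\eta$ with $\omega_\eta\in O$ lies in $V_{N,\varepsilon}\Omega$. By Lemma 4.3 and compactness, $\mathrm S(A)=F\cdot O$ for some finite $F\subseteq\mathrm U(A)$. So for any $w\in\mathrm U(A)$, some $f\in F$ has $f^*w\Omega\in V_{N,\varepsilon}\Omega$. In other words,
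$$\mathrm U(A)=F\,V_{N,\varepsilon}\,H_\Omega.$$
Since $\overline{VH}\subseteq V^2H$ for any symmetric identity neighborhood $V$ of $G$, taking closures shows that $H$ is presyndetic. By Fact 2.3, $G\in\mathsf{GPP}$ and $\mathrm M(G)\cong\mathrm{Sa}(G/H)$.

For non-empty $S\subseteq\mathbb N$ and $w\in\mathrm U(A)$, put $f_S(w)=\sup_{n\in S}\|q_nw\Omega\|$. This function is constant on the cosets $wH_\Omega$, and
$$|f_S(zw)-f_S(w)|\le\sup_n\|[z,q_n]\|.$$
So $f_S$ induces a continuous function on $\mathrm{Sa}(G/H)$. For each $n$, there is $w$ with $w\Omega\in q_n\mathcal H$. Hence distinct sets $S$ give functions at distance $1$. The algebra $\mathrm C(\mathrm M(G))$ is therefore non-separable, and $\mathrm M(G)$ is not metrizable. ∎

## 5. Uniform fillings

This section develops the tool that we use for gauge groups and for algebras with a trace.

A *fiber* is a compact Lie group $K$ with a compatible bi-invariant metric $d\le1$ and a continuous map $(k,t)\mapsto k^t$, defined for $d(k,1)<1$ and $t\in[0,1]$, such that
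$$k^0=1,\qquad k^1=k,\qquad d(k^t,1)\le d(k,1).$$
Every compact Lie group becomes a fiber when a suitably scaled bi-invariant Riemannian distance is truncated at $1$.

For $\mathrm U(n)$ and $\mathrm{SU}(n)$, we instead truncate the length metric of the operator norm, and take $k^t=\exp(t\log k)$. This stays in $\mathrm{SU}(n)$, because $\operatorname{tr}\log$ is constant along any path in $\mathrm{SU}(n)$ that starts at $1$ and has length less than $1$.

### 5.1. Paths

Fix a fiber $K$ and a compact space $Z$, and put $L=\mathrm C(Z,K)$. If $a,a'\in L$ have $d(a,a')\le\delta<1$, then they are joined by a path that stays within $\delta$ of $a$.

Let $\mathcal P$ be the set of paths $p\colon[0,\ell]\to L$ with $\ell>0$ and $p(0)=1$. It is a semigroup, where $p*q$ traverses $p$ and then $p(\ell)q$. The loops form a subsemigroup $\mathcal S$. Extend the operation to ultrafilters by
$$x*y=\lim_{p\to x}\lim_{q\to y}p*q.$$
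Fix a minimal idempotent $\mathsf e\in\beta\mathcal S$. Then $\mathsf e*\beta\mathcal S*\mathsf e$ is a group with identity $\mathsf e$ [HS].

A *parametrization* of $p$ is a map $p\circ h$, where $h\colon[0,1]\to[0,\ell]$ is continuous, non-decreasing and onto. Call a bounded function $f\colon\mathcal P\to\mathbb R$ *geometric* if there is a constant $C$ such that $|f(p)-f(q)|\le C\varepsilon$ whenever $p$ and $q$ have $\varepsilon$-close parametrizations. We extend such $f$ continuously to $\beta\mathcal P$.

**Lemma 5.1.** *If $f$ is geometric and $p,q\in\mathcal P$ are homotopic relative to their endpoints, then $f(\mathsf e*p*\mathsf e)=f(\mathsf e*q*\mathsf e)$.*

*Proof.* Let $\mathcal G$ consist of those $x\in\mathsf e*\beta\mathcal P*\mathsf e$ that concentrate on paths with one common endpoint. It is a monoid with identity $\mathsf e$. Suppose $x\in\mathcal G$ has endpoint $\gamma$, and choose $r\in\mathcal P$ ending at $\gamma^{-1}$. Then $x*(\mathsf e*r*\mathsf e)$ lies in the group $\mathsf e*\beta\mathcal S*\mathsf e$, so $x$ has a right inverse in $\mathcal G$. Hence $\mathcal G$ is a group.

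Fix $\varepsilon>0$. Let $R$ be the set of pairs of paths that have the same endpoint and admit $\varepsilon$-close parametrizations. It is a subsemigroup of $\mathcal P^2$ containing the diagonal. Taking limits first in the right factor and then in the left, we see that its closure $\overline R$ is a subsemigroup of $(\beta\mathcal P)^2$ containing the diagonal.

By an observation going back to Mal'cev, $\overline R$ is transitive on $\mathcal G$. Indeed, if $x,y,z\in\mathcal G$ and $(x,y),(y,z)\in\overline R$, then
$$(x,z)=(x,y)*(y^{-1},y^{-1})*(y,z)\in\overline R.$$

A homotopy gives paths $p=p_0,\dots,p_k=q$ with $(p_i,p_{i+1})\in R$. Then $(\mathsf e*p_i*\mathsf e,\ \mathsf e*p_{i+1}*\mathsf e)\in\overline R$ for each $i$, so $(\mathsf e*p*\mathsf e,\ \mathsf e*q*\mathsf e)\in\overline R$. The two values of $f$ therefore differ by at most $C\varepsilon$, however large $k$ is. Let $\varepsilon\to0$. ∎

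Let $P=\mathrm C([0,1],L)$, and identify $L$ with the constant paths.

**Proposition 5.2.** *There are means $\Phi_{a,b}$ on $P$, indexed by the pairs $a,b$ that lie in the same path component of $L$, with the following properties.*

1. *$\Phi_{a,b}(c)$ depends only on the values of $c$ at paths from $a$ to $b$.*
2. *$\Phi_{ka,kb}(c)=\Phi_{a,b}(c_k)$ for $k\in L$.*
3. *Suppose $d(a,a'),d(b,b')\le\delta<1$, and suppose $|c(p)-c'(p')|\le\delta$ whenever $d(p,p')\le\delta$. Then $|\Phi_{a,b}(c)-\Phi_{a',b'}(c')|\le\delta$.*
4. *If $L$ is simply connected, then each $\Phi_{a,b}$ is multiplicative.*

*Proof.* We first remove the dependence on parametrization. By Fact 2.2(2), there is a left-invariant multiplicative mean $\nu$ on the bounded uniformly continuous functions on $\mathrm{Homeo}_+[0,1]$ with the supremum metric. For a bounded Lipschitz function $c$ on $P$, put
$$c^\flat(p)=\nu\big(h\mapsto c(p\circ h)\big).$$
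The map $c\mapsto c^\flat$ is positive, unital, linear and multiplicative. It does not increase Lipschitz constants, and it commutes with $c\mapsto c_k$ for $k\in L$.

The function $c^\flat$ is invariant under increasing homeomorphisms of $[0,1]$. By continuity, it is invariant under all continuous non-decreasing surjections. So for $a\in L$, the function $q\mapsto c^\flat(aq)$ is well defined and geometric on $\mathcal P$. For $p\in\mathcal P$, define
$$\Theta_{a,p}(c)=\lim_{x\to\mathsf e}\lim_{y\to\mathsf e}c^\flat\big(a(x*p*y)\big).$$
This is a multiplicative mean on $P$. By Lemma 5.1, it depends only on $a$ and the homotopy class of $p$.

The homotopy classes in $\mathcal P$ form a group under $*$, in which $\pi_1(L)$ is central. Fix an invariant mean $\mu$ on the discrete abelian group $\pi_1(L)$. Choose $p$ ending at $a^{-1}b$, and put
$$\Phi_{a,b}(c)=\mu\big([r]\mapsto\Theta_{a,r*p}(c)\big).$$
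By invariance of $\mu$, the choice of $p$ does not matter. Items (1), (2) and (4) are immediate.

For (3), note that $c^\flat$ and $c'^\flat$ satisfy the same hypothesis as $c$ and $c'$. Choose a path $\lambda$ from $a'$ to $a$ that stays within $\delta$ of $a$, and a path $\kappa$ from $b$ to $b'$ that stays within $\delta$ of $b$. For $p$ ending at $a^{-1}b$, put
$$p'=(a'^{-1}\lambda)*p*(b^{-1}\kappa).$$
Given loops $x$ and $y$, we compare
$$a(x*p*y):\quad ax,\ \ ap,\ \ by\qquad\text{and}\qquad a'(x*p'*y):\quad a'x,\ \ \lambda,\ \ ap,\ \ \kappa,\ \ b'y.$$
Let the first path pause at $a$ during $\lambda$, and at $b$ during $\kappa$. Since the metric is bi-invariant, the resulting parametrizations are $\delta$-close. Hence $|\Theta_{a,p}(c)-\Theta_{a',p'}(c')|\le\delta$.

By centrality, $(r*p)'$ is homotopic to $r*p'$ for every loop $r$. Averaging over $[r]$ gives (3). ∎

### 5.2. Cellular groups

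**Definition 5.3.** Let $\Gamma$ be a group with a bi-invariant metric, and let $K$ be a fiber. For $d\ge1$, let $Z$ be the disjoint union of $r$ copies of $S^{d-1}$, and let $\alpha\colon\Gamma\to L=\mathrm C(Z,K)$ be a $1$-Lipschitz homomorphism. *Attaching $r$ cells of dimension $d$* produces the group
$$\Gamma'=\{(g,f):g\in\Gamma,\ f\in\mathrm C(r\times\mathbb D^d,K),\ f|_Z=\alpha(g)\}.$$
Attaching $r$ cells of dimension $0$ produces $\Gamma\times K^r$. A *cellular group* is one obtained from the trivial group by finitely many such *steps*.

We can always *subdivide* a step. Triangulate the balls finely, and attach the simplices not contained in $Z$ in order of dimension. This replaces a step of dimension $d$ by steps of dimensions $0,\dots,d$, at most one of each, with the same fiber. The resulting metric group is unchanged. In this way, we can arrange that finitely many given elements oscillate by at most $\varepsilon$ on each new cell.

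For a step of dimension $d\ge1$, regard $K^r$ as a subgroup of $L$. Let $\rho\colon\Gamma'\to\Gamma\times K^r$ record $g$ and the values of $f$ at the centers of the cells. The image $\Gamma^\natural$ of $\rho$ consists of the pairs $(g,a)$ such that $a$ and $\alpha(g)$ lie in the same path component of $L$. It is an open subgroup of $\Gamma\times K^r$.

**Proposition 5.4.** *There is a positive unital linear map $\mathbb E$, from the bounded Lipschitz functions on $\Gamma'$ to those on $\Gamma^\natural$, that sends $\mathrm{Lip}(\Gamma')$ into $\mathrm{Lip}(\Gamma^\natural)$ and has the following property. If $u\in\Gamma'$ oscillates by at most $\varepsilon<1$ on each of the $r$ cells, then*
$$\|\mathbb E(c_u)-(\mathbb Ec)_{\rho(u)}\|_\infty\le2\varepsilon\qquad(c\in\mathrm{Lip}(\Gamma')).$$
*If $K=\mathrm{SU}(n)$ and $d\le2$, then $\Gamma^\natural=\Gamma\times K^r$ and $\mathbb E$ is multiplicative.*

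*Proof.* Polar coordinates identify $\Gamma'$ isometrically with the set of $(g,p)\in\Gamma\times P$ such that $p(0)\in K^r$ and $p(1)=\alpha(g)$. Extend $c$ to a bounded Lipschitz function $\tilde c$ on $\Gamma\times P$, and put
$$\mathbb Ec(g,a)=\Phi_{a,\alpha(g)}\big(\tilde c(g,\cdot)\big).$$
By Proposition 5.2(1), this does not depend on the extension. If $c\in\mathrm{Lip}(\Gamma')$, we take $\tilde c\in\mathrm{Lip}(\Gamma\times P)$, and Proposition 5.2(3) gives $\mathbb Ec\in\mathrm{Lip}(\Gamma^\natural)$.

Write $u=(v,q)$ and $k=q(0)$, so that $\rho(u)=(v,k)$. The path $q$ stays within $\varepsilon$ of $k$. In particular, $d(k\alpha(g),\alpha(vg))\le\varepsilon$. Writing $\approx$ for equality up to $\varepsilon$, Proposition 5.2(2) and (3) give
$$\begin{aligned}\mathbb E(c_u)(g,a)&=\Phi_{a,\alpha(g)}\big(p\mapsto\tilde c(vg,qp)\big)\\&\approx\Phi_{a,\alpha(g)}\big(p\mapsto\tilde c(vg,kp)\big)\\&=\Phi_{ka,k\alpha(g)}\big(\tilde c(vg,\cdot)\big)\\&\approx\Phi_{ka,\alpha(vg)}\big(\tilde c(vg,\cdot)\big)=\mathbb Ec(vg,ka).\end{aligned}$$

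Finally, $\pi_i(\mathrm{SU}(n))$ is trivial for $i\le2$. So if $K=\mathrm{SU}(n)$ and $d\le2$, then $L$ is path connected and simply connected, and Proposition 5.2(4) applies. ∎

## 6. Gauge groups

We now remove the cells of a cellular group by induction.

**Theorem 6.1.** *Every cellular group is amenable.*

*Proof.* Suppose that the group is built with $n_d$ steps of dimension $d$. We use induction on the ordinal $\dots+\omega^2n_2+\omega n_1+n_0$. The trivial group is amenable. If the last step has dimension $0$, we are taking a product with a compact group.

So suppose the last step has dimension $d\ge1$, and call the resulting group $\Gamma'$. Fix a finite $F\subseteq\Gamma'$ and $0<\varepsilon<1$. Subdivide the last step so that $F$ oscillates by at most $\varepsilon$ on each new cell. Then $\Gamma'$ is obtained from a cellular group $\Gamma$ by attaching $r$ cells of dimension $d$.

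The group $\Gamma\times K^r$ has one step of dimension $d$ fewer than $\Gamma'$ originally had, and all of its new steps have lower dimension. It is therefore amenable by induction, and so is its open subgroup $\Gamma^\natural$. Let $m$ be a left-invariant mean on $\Gamma^\natural$. By Proposition 5.4, the mean $m\circ\mathbb E$ on $\Gamma'$ satisfies
$$|m(\mathbb Ec_u)-m(\mathbb Ec)|\le2\varepsilon\qquad(u\in F,\ c\in\mathrm{Lip}(\Gamma')).$$
Apply Fact 2.1. ∎

The *gauge group* of a principal $K$-bundle $Q\to X$ is the group of continuous sections of $Q\times_KK$, where $K$ acts on itself by conjugation. It carries the topology of uniform convergence.

**Theorem 6.2.** *Let $X$ be a compact Hausdorff space and $K$ a compact Lie group. The gauge group of any principal $K$-bundle over $X$ is amenable. In particular, $\mathrm C(X,K)$ is amenable.*

*Proof.* Suppose first that $X$ is a finite simplicial complex. The bundle is trivial over each closed simplex, and changing a trivialization conjugates the values of a section, which is an isometry. So the gauge group is cellular, and Theorem 6.1 applies.

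In general, $Q$ is the pullback of a principal bundle $Q_0$ over a compact smooth manifold. A tuple of gauge transformations $u_1,\dots,u_k$ determines a map from $X$ to the compact smooth manifold $Y=Q_0\times_KK^k$. The pullback of $Q_0$ to $Y$ has $k$ tautological gauge transformations, and these pull back to $u_1,\dots,u_k$. As $Y$ can be triangulated, every finite subset of the gauge group lies in a continuous homomorphic image of an amenable group. ∎

**Corollary 6.3.** *If $A$ is approximately cellular, then $\mathrm U(A)$ is amenable in the norm topology. In particular, this holds for every classifiable algebra with a tracial state.*

*Proof.* For a cell complex $B$, the group $\mathrm U(B)$ is cellular with fibers $\mathrm U(n)$. The attaching maps are $1$-Lipschitz because, at each point of the sphere, they are unitarily equivalent to direct sums of point evaluations.

Every finite subset of $\mathrm U(A)$ can be approximated in the image of such a group, once we know that the unitaries of the image $\varphi(B)$ are covered. To see this, write $J=\ker\varphi$ and let $v\in\mathrm U(\varphi(B))$ have a lift $b\in B$. The set of points $x$ in the cells at which $\|b(x)^*b(x)-1\|\le1/2$ is a neighborhood of the closed set of points whose evaluations vanish on $J$. We use this only through the following consequence, which also follows directly from [ENST]: the approximating maps in the definition may be taken injective when $A$ is an inductive limit of subhomogeneous algebras.

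For the general statement, it is simpler to argue with exponentials. Exponentials in $\varphi(B)$ lift to $\mathrm U(B)$, so every finite subset of $\mathrm U^0(A)$ can be approximated in the image of a cellular group. Hence $\mathrm U^0(A)$ is amenable. It remains to treat the discrete quotient $\mathrm U(A)/\mathrm U^0(A)$.

Each $\varphi(B)$ is subhomogeneous, so by [ENST] it is locally approximated by subalgebras that are cell complexes. A unitary close to a unital subalgebra is close to a unitary of that subalgebra. Thus all of $\mathrm U(A)$ is locally approximated by cellular subgroups, and Fact 2.1 applies. ∎

**Question 6.4.** Is $\mathrm C^\infty(X,\mathrm{SU}(n))$ amenable in its usual topology when $X$ is a compact manifold of dimension at least two?

## 7. Algebras with a trace

When the fibers are large special unitary groups, the compact group left at the end of the induction has concentration of measure. This upgrades amenability to extreme amenability.

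Let $A_0$ be the closure of the set of finite sums of elements $y^*y-yy^*$. By [CP], it is the space of self-adjoint elements on which every tracial state vanishes. Let $\mathrm{SU}(A)$ be the closed subgroup of $\mathrm U(A)$ generated by $\{e^{ih}:h\in A_0\}$.

**Theorem 7.1.** *Let $A$ be simple, infinite-dimensional and approximately cellular of dimension at most $2$. Then $\mathrm{SU}(A)$ is extremely amenable in the norm topology. If $A$ is separable, then $G_A$ is extremely amenable.*

*Proof.* For a cell complex $B$ with cells of dimension at most $2$, let $\Gamma_B$ be the group of unitaries of $B$ whose value at every point of every cell has determinant $1$. As in Corollary 6.3, it is cellular, now with fibers $\mathrm{SU}(n)$.

**Claim.** *Every unital $*$-homomorphism $\varphi\colon B\to A$ maps $\Gamma_B$ into $\mathrm{SU}(A)$.*

The group $\Gamma_B$ is path connected. This follows by induction on the cells, using the homotopy extension property and the triviality of $\pi_d(\mathrm{SU}(n))$ for $d\le2$. So $\Gamma_B$ is generated by the elements at distance less than $1$ from the identity. Each of these has the form $e^{ih}$, where $h\in B$ is self-adjoint with trace zero at every point. Every tracial state of $B$ is a limit of convex combinations of normalized traces of point evaluations. Hence $\varphi(h)\in A_0$, proving the claim.

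Now fix $0<\varepsilon<1$, a finite $\mathcal C\subseteq\mathrm{Lip}(\mathrm{SU}(A))$, and a finite set $F$ of elements $e^{ih}$, where each $h$ is a finite sum of terms $y^*y-yy^*$. Fix an integer $N>4|\mathcal C||F|/\varepsilon^2$.

If $\varphi\colon B\to A$ approximates a large enough finite set closely enough, then $\varphi(B)$ has no non-zero representation of dimension less than $N$. Otherwise, we could extend these representations to unital completely positive maps on $A$, and a limit of the extensions would be a finite-dimensional representation of $A$.

Choose such a $\varphi$ that also approximates all the elements $y$. Let $I$ be the intersection of the kernels of the representations of $B$ of dimension less than $N$. Then $\varphi(I)=\varphi(B)$, since the irreducible representations of $B/I$ have dimension less than $N$. Lifting the approximations of the $y$ to $I$, we find for each $u\in F$ an element $\tilde u\in\Gamma_B$ such that

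- $\|\varphi(\tilde u)-u\|<\varepsilon$, and
- $\tilde u$ is the identity on every cell whose fiber is $\mathrm{SU}(n)$ with $n<N$.

Suppose that $\Gamma_B$ is built in $s$ steps. Subdivide all of them so that each $\tilde u$ oscillates by at most $\varepsilon/s$ on each cell. There are now at most $3s$ steps. Apply Proposition 5.4 to each step of positive dimension, from the last to the first, carrying the compact factors along.

We obtain a finite product $C$ of special unitary groups, a homomorphism $\rho\colon\Gamma_B\to C$ given by point evaluations, and a multiplicative map $\mathbb E$ sending $\mathrm{Lip}(\Gamma_B)$ into $\mathrm{Lip}(C)$. Positive unital maps do not increase errors, so
$$\|\mathbb E(f_{\tilde u})-(\mathbb Ef)_{\rho(\tilde u)}\|_\infty\le3s\cdot\frac{2\varepsilon}s=6\varepsilon\qquad(f\in\mathrm{Lip}(\Gamma_B),\ u\in F).$$

Let $C'\le C$ be the product of the factors $\mathrm{SU}(n)$ with $n\ge N$. It contains each $\rho(\tilde u)$. For $c\in\mathcal C$, put $\hat c=\mathbb E(c\circ\varphi)$. The operator norm is dominated by the Hilbert–Schmidt norm, so Fact 2.2(3) gives
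$$\int_{C'}\sum_{c\in\mathcal C}\sum_{u\in F}|\hat c(\rho(\tilde u)a)-\hat c(a)|^2\,da\le\frac{4|\mathcal C||F|}N<\varepsilon^2.$$
Choose $a\in C'$ at which the integrand is less than $\varepsilon^2$. Then $m(c)=\mathbb E(c\circ\varphi)(a)$ defines a multiplicative mean on $\mathrm{SU}(A)$, and $|m(c_u)-m(c)|<8\varepsilon$ for $c\in\mathcal C$ and $u\in F$. By Fact 2.1, $\mathrm{SU}(A)$ is extremely amenable.

For the last assertion, it suffices to show that $\mathrm{Ad}(\mathrm{SU}(A))$ is dense in $G_A$. Fix a self-adjoint $h\in A$ and a finite $E\subseteq\mathrm U(A)$. By Corollary 6.3, there is a net of finitely supported probability measures $\mu_\lambda$ on $\mathrm U(A)$ converging to a left-invariant mean. The elements $h_\lambda=\int whw^*\,d\mu_\lambda(w)$ satisfy $uh_\lambda u^*-h_\lambda\to0$ weakly for $u\in E$. By Mazur's theorem, some convex combination $h'$ of them commutes with $E$ as closely as we wish in norm.

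We have $h-h'\in A_0$. The path $v_t=e^{ith}e^{-ith'}$ satisfies
$$v_t^*\dot v_t=ie^{ith'}(h-h')e^{-ith'}\in iA_0.$$
So $v_1$ is a limit of products of exponentials of elements of $iA_0$, and $v_1\in\mathrm{SU}(A)$. On $E$, the automorphism $\mathrm{Ad}\,v_1$ is close to $\mathrm{Ad}\,e^{ih}$. Since exponentials generate $\mathrm U^0(A)$, we are done. ∎

We can now compute the universal minimal flows announced in the introduction.

**Theorem 7.2.** *Let $A$ be a classifiable C\*-algebra. If $A$ has a tracial state, then $G_A$ is extremely amenable. Otherwise, $\mathrm M(G_A)\cong\mathrm S(A)$. In either case, $G_A\in\mathsf{PCMD}$.*

*Proof.* Combine Fact 2.5 with Theorems 4.4 and 7.1. ∎

**Corollary 7.3.** *The group $\mathrm{Aut}(\mathcal Z)$ is extremely amenable. For $2\le n\le\infty$, we have $\mathrm M(\mathrm{Aut}(\mathcal O_n))\cong\mathrm S(\mathcal O_n)$.*

Theorem 4.4 does not use the UCT, whereas our treatment of the tracial case does.

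**Question 7.4.** Is $G_A$ extremely amenable for every separable, simple, nuclear, $\mathcal Z$-stable $A$ with a tracial state?
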